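\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\noin}{\noindent}
\newcommand{\itm}[1]{\par\smallskip\noindent{\bf (#1)}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\KK}{{\mathbb{K}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\hQ}{\widehat{\mathbb{Q}}}
\newcommand{\hZ}{\widehat{\mathbb{Z}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bN}{{\mathbf{N}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bU}{{\mathbf{U}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
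\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Cyclotomic splitting fields of irreducible \\
representations of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\small

\begin{abstract}
\noin Every irreducible complex representation of a finite group can be written over the field of $m$-th roots of unity, where $m$ is the order of a single element of the group. This sharpens Brauer's Splitting Theorem, in which $m$ is the exponent. The theorem controls the Schur index as well as the character values; the assertion about the values alone is Feit's conjecture. The proof uses the classification of the finite simple groups. Without the classification, we show that the conductor of an irreducible character is the order of an eigenvalue whenever it has at most six prime divisors.

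\smallskip
\noin 2020 {\it Mathematics Subject Classification.} Primary: 20C15; Secondary: 20C33, 16K20.

\smallskip
\noin {\it Keywords:} splitting fields, Schur indices, primitive representations, Deligne--Lusztig induction.
\end{abstract}

\section{Introduction and conclusions}

Throughout, $G$ is a finite group, and an {\bf irrep} of $G$ is an irreducible complex representation. Our question is which roots of unity are needed to write down the matrices of one given irrep. Let $\QQ_m$ be the field generated by the $m$-th roots of unity. Brauer's Splitting Theorem \cite{Bra47} says that $\QQ_m$ serves for all the irreps at once when $m$ is the exponent of $G$.

For $p$-groups, much more is known, through work of Witt \cite{Wit52} and Roquette \cite{Roq58} and the theory of genotypes in Barker \cite{Bar}. Each irrep is induced, with no change of character field or Schur index, from a cyclic, dihedral, semidihedral or quaternion subquotient. Its arithmetic is therefore governed by one cyclic subgroup. In an arbitrary group, the exponent is assembled from many elements, and it can be far larger than the order of any of them. We shall show that one cyclic subgroup is nevertheless enough.

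\begin{thm} \label{main}
{\rm (Element Splitting Theorem)} Let $\chi$ be an irrep of a finite group $G$. Then $G$ has an element whose order $m$ is such that $\chi$ is affordable over $\QQ_m$.
\end{thm}

We identify irreps with their characters. The field generated by the values of $\chi$ is written $\QQ[\chi]$. The {\bf conductor} $c(\chi)$ is the least $n$ such that $\QQ[\chi] \leq \QQ_n$. The Schur index of $\chi$ over a field $\KK$ is written $m_\KK(\chi)$. Since $\QQ_m$ is Galois over $\QQ$, the same $m$ serves for every Galois conjugate of $\chi$, and the theorem has the following immediate consequences.

\begin{cor} \label{cons}
Let $\chi$ and $m$ be as in the theorem.

\itm{1} The Wedderburn component of $\QQ G$ associated with $\chi$ is Morita equivalent to a crossed product of $\QQ_m$ with a subgroup of $(\ZZ/m)^\times$.

\itm{2} The integer $m_\QQ(\chi) \, |\QQ[\chi] : \QQ|$ divides $|(\ZZ/m)^\times|$.

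\itm{3} The group $G$ has an element of order $c(\chi)$.
\end{cor}

The closest earlier work concerns part (3), which is Feit's conjecture \cite{Fei80}. It has its roots in theorems of Blichfeldt, Burnside and Brauer \cite{Bra64}. It was proved for solvable groups by Amit--Chillag \cite{AC86} and Ferguson--Turull \cite{FT86}. Boltje--Kleshchev--Navarro--Tiep \cite{BKNT} reduced it to an inductive condition on simple groups, which they verified for the alternating groups, the sporadic groups and some groups of small Lie rank; see also Tapp \cite{Tap}. We neither use nor verify that condition.

Theorem \ref{main} asks for considerably more than part (3). For example, let $r$ be an odd prime, let $k$ divide $r-1$, and let $G = C_r \rtimes C_{k(r-1)}$, where a generator acts as a primitive root. A faithful irrep has character field $\QQ_k$ and Schur index $k$. So the Schur index over $\QQ_{c(\chi)}$ can be any positive integer. The Brauer--Witt Theorem locates the $\ell$-part of a Schur index in a hyperelementary subgroup, but the subgroup changes with the prime $\ell$. We need one element that accounts for the character field and for all the primary parts of all the local indices.

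The method is as follows. In Section 2, Brauer induction at the prime $2$ yields a nilpotent subgroup whose exponent accounts for the $2$-part of the Schur index and for much of the conductor. The subgroup can be steered by an auxiliary virtual character. In Section 3, we factorize a primitive irrep into layers, one for each chief factor of $G$. Sections 4 and 5 show that the primes not yet accounted for must divide the order of the semisimple parameter of a layer of Lie type. For those primes, Deligne--Lusztig induction supplies the auxiliary character. Section 6 assembles the proof. We rely on the classification of the finite simple groups, on a little data from the Atlas \cite{Atl}, and on the known Schur indices of the covers of the alternating and sporadic groups.

Boltje--Kleshchev--Navarro--Tiep have also conjectured that some element of $G$ has an eigenvalue of order $c(\chi)$ in the irrep $\chi$; see \cite[Conjecture A]{BN}. We do not prove that in general. Corollaries \ref{six} and \ref{noLie} give some cases.

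\section{Detection on nilpotent subgroups}

For a prime $r$, we write $\hQ_r$ and $\hZ_r$ for the $r$-adic numbers and integers. We write $m_r(\chi)$ for the Schur index over $\hQ_r$, and $n_r$ for the $r$-part of an integer $n$. The following standard facts can be found in Curtis--Reiner \cite[Section 74]{CR87} and Yamada \cite[Chapters 4 and 5]{Yam74}.

\begin{thm} \label{schur}
Let $\chi$ be an irrep of $G$, and let $\KK$ be a field containing $\QQ[\chi]$.

\itm{1} The index $m_\KK(\chi)$ divides the multiplicity of $\chi$ in any character affordable over $\KK$.

\itm{2} If $\KK$ is a number field, then $m_\KK(\chi)$ is the least common multiple of the indices over the completions of $\KK$. At the infinite places and the places above $2$, those indices are at most $2$.

\itm{3} Let $r$ be an odd prime. Then $m_r(\chi)$ divides $r-1$, and it is $1$ if $r$ does not divide $|G|$. If $\KK$ contains $\hQ_r$ and the $r$-th roots of unity, then $m_\KK(\chi) = 1$.
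\end{thm}

We identify the Galois group of the maximal cyclotomic field with $\prod_r \hZ_r^\times$. The factor $\hZ_r^\times$ is the inertia group at $r$. A character fixed by it is called {\bf $r$-rational}. For odd $r$, two elements of $\hZ_r^\times$ will matter: the element $\tau_r = -1$, and a generator $\sigma_r$ of the group of roots of unity of odd order. Note that $\sigma_r = 1$ when $r$ is a Fermat prime, in particular when $r < 7$.

Let $\chi$ be an irrep, let $n = c(\chi)$, and let $\Gamma = \Gal(\QQ[\chi]/\QQ)$. For a prime $r$ dividing $n$, let $\Gamma_r$ be the image in $\Gamma$ of
$$U_r = \{ \gamma \in \hZ_r^\times : \gamma \equiv 1 \bmod n_r/r \} \, .$$
By the minimality of $n$, the group $\Gamma_r$ is non-trivial. It has order $r$ when $r^2$ divides $n$, and this always holds when $r=2$. Given a prime $\ell$ and a linear character $\lambda$ of $\Gamma$, we say that $r$ is {\bf detected} by $(\ell, \lambda)$ if $\ell$ divides $|\Gamma_r|$ or $\lambda$ is non-trivial on $\Gamma_r$. We write $\ZZ_{(\ell)}$ for the ring of rationals with denominator prime to $\ell$.

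The next lemma is a Galois-twisted form of the Brauer--Witt argument.

\begin{lem} \label{detect}
{\rm (Detection Lemma)} Let $f$ be a $\ZZ_{(\ell)}$-combination of irreps of $G$ in which $\chi$ has coefficient $1$ and the other Galois conjugates of $\chi$ have coefficient $0$. Then there exist a nilpotent subgroup $E \leq G$ and a linear character $\phi$ of a subgroup of $E$ such that:

\itm{1} The function $f$ is not identically zero on $E$.

\itm{2} The multiplicity of $\phi$ in the restriction of $\chi$ is prime to $\ell$.

\itm{3} The order of $\phi$ is divisible by $n_r$ for every $r$ detected by $(\ell, \lambda)$.
\end{lem}

\begin{proof}
Put $\Xi = \sum_{\gamma \in \Gamma} \lambda(\gamma) \chi^\gamma$. By Brauer's Induction Theorem, $1_G = \sum_i \ind_{E_i}^G(\nu_i)$ for some virtual characters $\nu_i$ of nilpotent subgroups $E_i$. Hence
$$1 = \la \Xi, f \ra = \sum_i \la \res_{E_i}^G(\Xi), \, \nu_i \res_{E_i}^G(f) \ra \, .$$
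Discard those $E_i$ on which $f$ vanishes. The irreps of a nilpotent group are monomial. So $1$ is a $\ZZ_{(\ell)}$-combination of algebraic integers
$$v(\phi) = \sum_{\gamma \in \Gamma} \lambda(\gamma) \la \chi^\gamma, \ind^G(\phi) \ra \, ,$$
where $\phi$ is a linear character of a subgroup of a remaining $E_i$. Choose $\phi$ such that $v(\phi)$ is not divisible by $\ell$.

Suppose that $n_r$ does not divide the order of $\phi$. Then $U_r$ fixes $\phi$, so the multiplicities in the sum are constant on the cosets of $\Gamma_r$. Therefore $v(\phi)$ is a multiple of $\sum_{\gamma \in \Gamma_r} \lambda(\gamma)$. When $r$ is detected, this number is zero or divisible by $\ell$. That proves (3). Finally, one of the multiplicities is prime to $\ell$, and we obtain (2) by replacing $\phi$ with a Galois conjugate.
\end{proof}

\begin{cor} \label{six}
Suppose that $c(\chi)$ has at most six prime divisors, or that $|\QQ[\chi] : \QQ|$ is a prime power. Then some element of $G$ has an eigenvalue of order $c(\chi)$ in the irrep $\chi$.
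\end{cor}

\begin{proof}
Take $f = \chi$. The values of $\phi$ are eigenvalues, so it suffices to find $(\ell, \lambda)$ detecting every $r$. If $\Gamma$ is an $\ell$-group, any $\lambda$ will do. In the other case, choose a subgroup of prime order in each $\Gamma_r$. A group is not a union of $q$ or fewer subgroups of index $q$. So, if at most $q$ of the chosen subgroups have order $q$, then some character of $q$-power order is non-trivial on all of them. Since $3 + 4 > 6$, at most one prime $q$ occurs more than $q$ times. Let $\ell$ be that prime, if it exists, and let $\lambda$ be the product of the characters found for the other primes.
\end{proof}

We shall also need a criterion for the triviality of local indices. Recall that a group is {\bf $\ell$-hyperelementary} when it has a cyclic normal $\ell$-complement.

\begin{lem} \label{local}
{\rm (Local Lemma)} Let $r$ be an odd prime and let $\ell$ be another prime. Suppose that every $\ell$-hyperelementary subgroup of $G$ lies in a subgroup of the form $(\la u \ra \rtimes W) \times A$, where $u$ is an $r$-element, $W$ has exponent dividing $r-1$, and $A$ is an $r'$-group. Then $m_r(\chi)$ is prime to $\ell$ for every irrep $\chi$ of $G$.
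\end{lem}

\begin{proof}
We first show that $m_r(\xi) = 1$ for every irrep $\xi$ of $\la u \ra \rtimes W$. Write $\xi = \ind(\omega \kappa)$, where $\omega$ is a linear character of $\la u \ra$ extended trivially over its stabilizer $W_0$, and $\kappa$ is an irrep of $W_0$. Since $W/W_0$ is cyclic, $\kappa$ extends to an irrep $\kappa_1$ of its stabilizer $W_1$. Then $\xi = \ind(\omega_1 \kappa_1)$, where $\omega_1$ is the irrep of $\la u \ra W_1$ induced from $\omega$. The trivial character of $W_1$ occurs once in $\omega_1$, so $\omega_1$ is affordable over $\QQ[\omega_1]$. The field $\hQ_r$ splits every subgroup of $W$. So $\kappa_1$ is affordable over $\hQ_r$, and an automorphism over $\hQ_r$ fixes $\xi$ if and only if it fixes $\omega_1$. Hence $m_r(\xi) = 1$. By Theorem \ref{schur}(3), the same holds for the irreps of $(\la u \ra \rtimes W) \times A$.

Let $\KK = \hQ_r[\chi]$. By Solomon's Induction Theorem, $\chi$ is a $\ZZ_{(\ell)}$-combination of the characters $\ind_E^G \res_E^G(\chi)$ with $E$ $\ell$-hyperelementary. Each of them is induced from a $\KK$-valued character of a subgroup of the stated form, so it is affordable over $\KK$. Now apply Theorem \ref{schur}(1).
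\end{proof}

\section{Layers of a primitive irrep}

In this section, $\chi$ is a primitive irrep of $G \neq 1$. Let $\widehat{G} \rightarrow G$ be a finite central extension to which every projective representation of $G$ lifts. Let $N_0 < N_1 < ... < N_k = \widehat{G}$ be the preimage of a chief series of $G$. The following factorization goes back to Clifford; compare Ferguson--Turull \cite{FT85}.

\begin{lem} \label{factor}
There are irreps $\alpha_j$ of $\widehat{G}$ such that $\chi = \alpha_1 \cdots \alpha_k$, and such that $\alpha_j$ is scalar on $N_{j-1}$ and irreducible on $N_j$. Moreover, $\alpha_1 \cdots \alpha_j$ is irreducible on $N_j$.
\end{lem}

\begin{proof}
Suppose that $\chi = \alpha_1 \cdots \alpha_{j-1} \beta$ with $\beta$ scalar on $N_{j-1}$. Then $\beta$ is irreducible and primitive, hence homogeneous on $N_j$. By Clifford theory, $\beta$ is a tensor product of two projective representations of $G$, the first irreducible on $N_j$ and the second scalar on $N_j$. Lift the first to an irrep $\alpha_j$ of $\widehat{G}$. Then $\beta = \alpha_j \beta'$ with $\beta'$ scalar on $N_j$, and we continue. The linear character left at the end is absorbed into $\alpha_k$. The last assertion follows by induction on $j$, on computing the commutant of $N_{j-1}$ and then that of $N_j$.
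\end{proof}

Let $V_j$ afford $\alpha_j$, let $X_j$ be the image of $\widehat{G}$ in $\GL(V_j)$, and let $S_j = N_j/N_{j-1}$. When $\dim V_j > 1$, the chief factor $S_j$ embeds in the projective linear group of $V_j$, and we define an irreducible normal subgroup $D_j$ of $X_j$ as follows. If $S_j$ is an abelian $\ell$-group, then the image of $N_j$ is nilpotent, and $D_j$ is its Sylow $\ell$-subgroup. Otherwise, $D_j$ is the derived subgroup of the image of $N_j$. It is then a central product of quasisimple groups, its {\bf components}, which $X_j$ permutes transitively.

We call $(X_j, D_j)$ a {\bf layer} of $\chi$, and we call it {\bf abelian} or {\bf perfect} in the two respective cases. Let $\theta_j$ be the character of $D_j$ on $V_j$, and let $Z_j$ be the group of scalars in $X_j$. Note that $X_j/Z_j$ is a quotient of $G$. When only one layer is in play, we drop the subscript.

Let $r$ be an odd prime. A layer is {\bf mild} at $r$ if $\alpha^{\sigma_r} = c \, \alpha$ for a linear character $c$ of $r$-power order. The factors $\alpha_j$ of degree $1$ always have this property. If $\sigma_r$ fixes $\theta$ then, by Gallagher's Theorem, $\alpha^{\sigma_r} = c \, \alpha$ for a unique linear character $c$ of $X/D$. We call it the {\bf twist}. Its uniqueness, applied to the groups $D \la x \ra$, gives the following test.

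\begin{lem} \label{test}
Suppose that, for every $r$-regular $x \in X$, the restriction of $\alpha$ to $D\la x \ra$ is fixed by $\sigma_r$. Then the layer is mild at $r$.
\end{lem}

Let $\Pi$ be a set of odd primes. A {\bf $\Pi$-probe} for a perfect layer is a class function $\alpha^\sharp = \alpha + \delta$ on $X$ satisfying the following two conditions.

\itm{P1} The function $\delta$ is a $\ZZ_{(2)}$-combination of irreps on which $Z$ acts as it does on $V$, and whose restrictions to $D$ contain no Galois conjugate of $\theta$.

\itm{P2} If $\alpha^\sharp(x) \neq 0$, then every prime in $\Pi$ divides the order of $xZ$.

\begin{lem} \label{galois}
{\bf (1)} For a perfect layer, $\QQ[\theta_j] \leq \QQ[\chi]$. For an abelian layer with $S_j$ an $\ell$-group, $\QQ_\ell \leq \QQ[\chi]$.

\itm{2} Let $f$ be obtained from $\alpha_1 \cdots \alpha_k$ by replacing some of the $\alpha_j$ with $\Pi_j$-probes. Then $f$ is a class function on $G$ satisfying the hypothesis of the Detection Lemma with $\ell = 2$. If $f(g) \neq 0$, then every prime in every $\Pi_j$ divides the order of $g$.
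\end{lem}

\begin{proof}
Let $W$ be a representation of $N_j$ that is homogeneous on $N_{j-1}$. Then $S_j$ acts on the matrix algebra $\End_{N_{j-1}}(W)$, and we obtain a projective representation $W^\flat$ of $S_j$. When $S_j$ is perfect, $W^\flat$ lifts uniquely to a linear representation of the universal cover of $S_j$. The construction is compatible with subrepresentations and with Galois conjugation. For a perfect layer, $\chi^\flat$ is a multiple of $\theta_j$. For an abelian layer, the commutator pairing of $\chi^\flat$ takes every $\ell$-th root of unity as a value. This proves (1).

By (P1), the group $N_0$ acts on every constituent of $f$ as it acts on $\chi$. So $f$ is defined on $G$. The difference $f - \chi$ is a $\ZZ_{(2)}$-combination of characters $W = \alpha_1 \cdots \alpha_{j-1} \delta' \eta$, where $\delta'$ is an irrep as in (P1) and $\eta$ is scalar on $N_j$. Now $W^\flat$ is a multiple of the restriction of $\delta'$ to $D_j$, so it contains no Galois conjugate of $\theta_j$. Hence $W$ contains no Galois conjugate of $\chi$. The last assertion follows from (P2).
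\end{proof}

\begin{lem} \label{abelian}
If $\tau_r$ fixes $\chi$, then every abelian layer is mild at $r$.
\end{lem}

\begin{proof}
By Lemma \ref{galois}(1), $D$ is an $\ell$-group with $\ell \neq r$. So $\theta$ is $r$-rational, and the twist $c$ is defined. Each coset of $D$ contains an element $x$ with $\alpha(x) \neq 0$. The number $|\alpha(x)|^2$ is the trace of $x$ acting by conjugation on $\End(V)$. This space has a basis consisting of coset representatives for $D/Z(D)$. So the trace is the sum of the values of a linear character of the subgroup of $D/Z(D)$ fixed by $x$. Being non-zero, it is a power of $\ell$. Thus $\alpha(x)$ is a unit at the primes above $r$. Since $\sigma_r$ lies in the inertia group, $c(x) \equiv 1$ modulo those primes. Therefore $c(x)$ has $r$-power order.
\end{proof}

\begin{pro} \label{assemble}
Let $r$ be an odd prime. Suppose that $\tau_r$ fixes $\chi$ and that every perfect layer is mild at $r$.

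\itm{1} Then $\sigma_r$ fixes $\chi$.

\itm{2} Suppose further that $\chi$ is $r$-rational, and that $m_r(\theta_j)$ is a power of $2$ for every perfect layer. Then $m_r(\chi)$ is a power of $2$.
\end{pro}

\begin{proof}
By Lemma \ref{abelian}, all the layers are mild. So $\chi^{\sigma_r} = c \chi$ with $c$ of $r$-power order. Applying $\tau_r$ gives $\chi^{\sigma_r} = c^{-1} \chi$. Hence $c^2 \chi = \chi$, and so $c \chi = \chi$. This proves (1).

For (2), the field $\KK = \hQ_r[\chi]$ is unramified over $\hQ_r$. We realize all the $V_j$ over an algebraic closure of $\KK$, whose valuation $v$ is normalized by $v(\KK^\times) = \ZZ$. Let $A_j$ be the $\KK$-span of the image of $N_j$ in $\End(V_1 \otimes ... \otimes V_k)$. Since $\chi$ is homogeneous on $N_j$, the algebra $A_j$ is central simple over $\KK$. It is a $\KK$-form of $\End(V_1 \otimes ... \otimes V_j)$. So $A_j = A_{j-1} \otimes C_j$, where the centralizer $C_j$ is a $\KK$-form of $\End(V_j)$. The index of $A_k$ is $m_r(\chi)$. So it suffices to show that the index of each $C_j$ is a power of $2$. We may assume that $\dim V_j > 1$.

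By the Skolem--Noether Theorem, each $g \in N_j$ acts as $a_g \otimes u_g$ with $a_g \in A_{j-1}^\times$ and $u_g \in C_j^\times$. The $u_g$ span $C_j$, and they define a homomorphism $S_j \rightarrow C_j^\times/\KK^\times$. If $S_j$ is perfect, this lifts to the universal cover. Then $C_j$ is the Wedderburn component for $\theta_j$ over $\KK$, and its index divides $m_r(\theta_j)$.

Now let $S_j$ be an elementary abelian $\ell$-group. Then $\ell \neq r$, and the degree of $C_j$ is a power of $\ell$. So we may assume that $\ell$ is odd. Put $\beta = \alpha_1 \cdots \alpha_{j-1}$. In each coset of $N_{j-1}$ in $N_j$, choose $g$ with $\beta(g) \neq 0$, and scale $a_g$ to have reduced trace $1$. Then $\beta(g) a_g$ is the matrix of $g$ in the representation $\beta$. Consequently $u_g/\beta(g)$ has finite order. Since $u_g^\ell \in \KK^\times$, we have
$$\ell \, v(\beta(g)) = v(u_g^\ell) \in \ZZ \, .$$
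By mildness, $\beta(g)^{r^i}$ is fixed by $\sigma_r$ for some $i$. The group $\hZ_r^\times/\la \sigma_r \ra$ is a pro-$\{2,r\}$-group, so $v(\beta(g)) \in \ZZ[1/2r]$. Hence $v(\beta(g)) \in \ZZ$, and we can rescale the $u_g$ so that every $u_g^\ell$ is a unit. They then span a twisted group algebra of $S_j$ over the valuation ring of $\KK$. As $\ell$ is invertible in that ring, this is an Azumaya algebra. The residue field is finite, so $C_j$ is split.
\end{proof}

\section{Layers of Lie type}

A perfect layer is {\bf of Lie type} if its components are quotients of a quasisimple group $\bH_0^{F_0}$, where $\bH_0$ is a simple simply connected algebraic group in characteristic $p > 0$ and $F_0$ is a Steinberg endomorphism. We fix such a layer $(X, D)$. The first step is to make all the automorphisms algebraic. The device is restriction of scalars, as in Digne \cite{Dig99} and Ruhstorfer \cite{Ruh22}.

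\begin{lem} \label{scalars}
There exist a simply connected semisimple group $\bH$ with a Steinberg endomorphism $F$, an action of $X/Z$ on $\bH$ by algebraic automorphisms commuting with $F$, and an $X$-equivariant central surjection $h \mapsto \bar{h}$ from $H = \bH^F$ to $D$. The action is faithful, and $\bar{h}$ acts as the conjugation $\ad(h)$. If $p \geq 5$, then $F$ is a Frobenius endomorphism over $\FF_p$.
\end{lem}

\begin{proof}
Write $F_0 = \epsilon \varphi^e$. Here $\varphi$ is the standard $p$-power Frobenius map or, if there is one, the exceptional isogeny whose square is that map. The factor $\epsilon$ is a graph automorphism, possibly trivial, commuting with $\varphi$. On $\bH_0^e$, put
$$T(x_1, ..., x_e) = (x_2, ..., x_e, \epsilon^{-1}(x_1)) \, , \qquad F = \varphi T^{-1} \, .$$
The first projection identifies the $F$-fixed points with $\bH_0^{F_0}$, and the algebraic automorphism $T$ induces $\varphi$ there. By Steinberg's theorem \cite[2.5.1]{GLS}, the automorphism group of the finite simple group splits over the inner-diagonal automorphisms. A complement is generated by $\varphi$ and the graph automorphisms commuting with $\epsilon$, subject to $\varphi$ being central and $\varphi^e = \epsilon^{-1}$. The same relations hold for $T$. So the whole automorphism group acts algebraically on $\bH_0^e$.

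Let $\bH$ be a product of copies of $\bH_0^e$, one for each component. Then $\Aut(D/Z(D))$ acts on $\bH$, and $X/Z$ embeds in $\Aut(D/Z(D))$. The surjection is equivariant because two homomorphisms from a perfect group that agree modulo the centre are equal.
\end{proof}

Let $\bH^*$ be the dual group. For Lusztig series and duality we refer to \cite{CE04} and \cite{GM20}. We regard $\theta$ as an irrep of $H$, lying in a rational series $\cE(H,s)$, and we call $s$ the {\bf parameter} of the layer. The Galois conjugates of $\theta$ lie in series whose parameters have the same order as $s$. In any finite reductive group, the central character of an irrep has order dividing the order of its parameter. Every prime $r \geq 7$ is good, so the connected centralizer of a semisimple element whose order involves only such primes is a Levi subgroup.

Let $\bP$ be a parabolic subgroup of $\bH$ with unipotent radical $\bU$ and an $F$-stable Levi complement $\bL$. Put $L = \bL^F$. The groups $H$ and $L$ act on the left and right of the variety
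$$Y = \{ y \in \bH : y^{-1} F(y) \in \bU \} \, .$$
Let $\cH^i$ be its compactly supported \'etale cohomology, with the coefficient field identified with $\CC$. We quote three results, valid for all connected reductive groups.

\itm{D1} The Lefschetz number $\Lambda(a)$ of an automorphism $a$ of $Y$ of finite order is an integer. It is unchanged if $Y$ is replaced by the fixed subvariety of a power of $a$ whose order is prime to $p$. See Deligne--Lusztig \cite[3.2, 3.3]{DL76}.

\itm{D2} If $\psi \in \cE(L,s')$, then every constituent of every $\cH^i \otimes_L \psi$ lies in $\cE(H,s')$. See Bonnaf\'e--Rouquier \cite[Section 11]{BR03}.

\itm{D3} If also $C^\circ_{\bH^*}(s') \leq \bL^*$, then $\cH^i \otimes_L \psi$ is non-zero for only one $i$, and that module $\Theta(\psi)$ does not depend on $\bP$. If $C_{\bH^*}(s') \leq \bL^*$, then $\Theta$ is a bijection $\cE(L,s') \rightarrow \cE(H,s')$. See \cite[Section 11]{BR03} and Bonnaf\'e--Dat--Rouquier \cite[Section 7]{BDR17}.

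\smallskip
We extend the construction to $X$ in the manner of Digne--Michel \cite{DM94}. Let $B$ be a subgroup of $X$ that contains $\bar{L}$ and stabilizes $\bP$ and $\bL$. Then $B \cap D = \bar{L}$, and $B$ acts on $Y$. For a $B$-module $M$ with character $\mu$, the left action of $H$ and the diagonal action of $B$ make $\cH^i \otimes_L M$ a $DB$-module. Let $R(\mu)$ be the alternating sum of these characters. Let ${}^*\!R(\alpha)$ be the alternating sum of the characters of the $B$-modules $\Hom_H(\cH^i, V)$. For $h \in H$ and $b \in B$,
\begin{align*}
R(\mu)(\bar{h} b) & = \frac{1}{|L|} \sum_{l \in L} \Lambda(y \mapsto h \, b(y) \, l^{-1}) \, \mu(\bar{l} b) \, , \\
{}^*\!R(\alpha)(b) & = \frac{1}{|H|} \sum_{h \in H} \Lambda(y \mapsto h \, b(y)) \, \alpha(\bar{h} b) \, .
\end{align*}

\begin{lem} \label{fixed}
Let $r$ be a prime other than $p$.

\itm{1} If a virtual character $\mu$ of $B$ vanishes on the elements that are $r$-regular modulo $Z$, then so does $R(\mu)$.

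\itm{2} Suppose that $\bL = C_\bH(z)$ for an $r$-element $z \in H$. If $b \in B$ has $r$-part $\bar{z}$, then ${}^*\!R(\alpha)(b) = \alpha(b)$.
\end{lem}

\begin{proof}
Let $a(y) = h \, b(y) \, l^{-1}$. In $\Aut(\bH)$, we have $\ad(a(y)) = (\bar{h}b) \ad(y) (\bar{l}b)^{-1}$. If $\Lambda(a) \neq 0$ then, by (D1), the $r$-part of $a$ fixes a point. So the $r$-parts of $\bar{h}b$ and $\bar{l}b$ are conjugate in $\Aut(\bH)$. This proves (1).

For (2), let $a(y) = h \, b(y)$. The $r$-part of $a$ has the form $y \mapsto h' y z^{-1}$ with $h' \in H$. If it fixes $y \in Y$, then $y$ and $F(y)$ both conjugate $z$ to $h'$. So $y^{-1}F(y) \in \bL \cap \bU = 1$. By (D1), $\Lambda(a)$ is the number of $y \in H$ with $h \, b(y) = y$. Each $y \in H$ satisfies this for exactly one $h$, and then $\bar{h} b = \bar{y} b \bar{y}^{-1}$.
\end{proof}

The next theorem is the main construction.

\begin{thm} \label{probe}
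{\rm (Probe Theorem)} Let $\Pi$ be a set of primes $r \geq 7$ that divide the order of $s$ and do not divide $|Z(D)|$. Then the layer has a $\Pi$-probe.
\end{thm}

\begin{proof}
Put $O = X/DZ$. We first reduce to the case where no prime in $\Pi$ divides $|O|$. The argument after that reduction will not need $X$ to be transitive on the components.

We claim that $1_O = \sum_i \ind_{E_i}^O(\nu_i)$, where $\nu_i$ is a $\ZZ_{(2)}$-combination of characters of $E_i$, supported on elements whose order is divisible by every odd prime divisor of $|E_i|$. By Brauer's Induction Theorem, it is enough to see this for a nilpotent group. Sort its elements according to the set of odd primes dividing their order. Each part lies in a normal Hall subgroup of odd index, and its characteristic function is a $\ZZ_{(2)}$-combination of characters. The claim follows.

Let $X_i$ be the preimage of $E_i$ in $X$, and let $\Pi_i$ be the set of primes in $\Pi$ not dividing $|E_i|$. If $\alpha_i^\sharp$ is a $\Pi_i$-probe for $(X_i, D)$, then $\sum_i \ind_{X_i}^X(\nu_i \alpha_i^\sharp)$ is a $\Pi$-probe for $(X,D)$. So we may assume that $O$ is a $\Pi'$-group.

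\smallskip
Next, we attach a triple $(\bL, \hat{t}, \psi)$ to $\theta$. In type $A$, let $\wt{\bH}$ be obtained from $\bH$ by replacing each factor $\SL_n$ with $\GL_n$. The actions of $F$ and $X$ extend to it. In the other types, let $\wt{\bH} = \bH$. Choose an irrep $\wt{\theta} \in \cE(\wt{H}, \wt{s})$ above $\theta$, where $\wt{s}$ lifts $s$. Let $\wt{t}$ and $t$ be the $\Pi$-parts of $\wt{s}$ and $s$. The centralizer of $\wt{t}$ is connected. This is clear in type $A$, and otherwise it holds because $Z(\bH)$ is a $\{2,3\}$-group. So the centralizer is a Levi subgroup. Let $\wt{\bL}$ be an $F$-stable Levi subgroup dual to it, and let $\hat{t}$ be the linear character of $\wt{L}$ dual to $\wt{t}$. By (D3), $\wt{\theta} = \Theta(\wt{\psi})$ for a unique $\wt{\psi} \in \cE(\wt{L}, \wt{s})$.

The conjugacy class of $(\wt{\bL}, \hat{t}, \wt{\psi})$ depends only on $\wt{\theta}$, in a way compatible with automorphisms. Indeed, suppose that $\wt{\theta}$ occurs in the Deligne--Lusztig character of $(\bT, \vartheta)$. Then, up to conjugacy, $\wt{\bL}$ is generated by $\bT$ and the root subgroups whose coroots are orthogonal to the $\Pi$-part of $\vartheta$. The character $\hat{t}$ extends that $\Pi$-part, and $\wt{\psi}$ lies in the series of $(\bT, \vartheta)$.

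Put $\bL = \wt{\bL} \cap \bH$, and restrict $\hat{t}$ to $L$. The operation $\Theta$ commutes with restriction to $L$ and $H$, and $\wt{\theta}$ is multiplicity-free on $H$. So there is exactly one constituent $\psi$ of $\res_L(\wt{\psi})$ such that $\theta$ occurs in $\Theta(\psi)$, and $\theta$ occurs there once. Another choice of $\wt{\theta}$ differs by a linear character of $\wt{H}/H$, which does not affect the triple. Also $\wt{H} = H \wt{L}$. Therefore the $H$-class of $(\bL, \hat{t}, \psi)$ depends only on $\theta$, and it is stable under $X$.

\smallskip
We claim that no other constituent of $\Theta(\psi)$ is a Galois conjugate of $\theta$. Only type $A$ needs attention. As $\psi'$ runs over the constituents of $\res_L(\wt{\psi})$, the modules $\Theta(\psi')$ partition the $\wt{H}/H$-orbit of $\theta$, and $\wt{H}/H$ permutes them transitively. So the constituents of $\Theta(\psi)$ form an orbit of a subgroup $J \leq \wt{H}/\wt{H}_\theta$. Its order is $|I(\wt{\theta}) : I(\wt{\psi})|$, where $I$ denotes the stabilizer under multiplication by the linear characters of $\wt{H}/H \cong \wt{L}/L$.

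Let $\hat{z} \in I(\wt{\theta})$ have $\Pi'$-order, with $z$ the corresponding central element of the dual group. Then $z \wt{s}$ is conjugate to $\wt{s}$, by an element that must centralize $\wt{t}$. So $\hat{z} \wt{\psi} \in \cE(\wt{L}, \wt{s})$, and (D3) gives $\hat{z} \wt{\psi} = \wt{\psi}$. Thus $J$ is a $\Pi$-group, and it has odd order.

Let $\iota$ be an inverse-transpose automorphism of $\wt{\bH}$ commuting with $F$. It sends every element of $\wt{H}$ to a conjugate of its inverse. So the composite of $\iota$ with complex conjugation preserves the orbit of $\theta$, inverts the action of $\wt{H}/H$, and commutes with the Galois action. If $\theta^\gamma = \theta^d$ with $d \in J$, then $\gamma$ acts on the whole orbit as $d$, and hence $d = d^{-1}$. So $d = 1$, and the claim is proved.

\smallskip
Now we choose $B$ and $\bP$. Let $B_0$ be the stabilizer of the triple in $X$, so that $X = DB_0$. The stabilizer of $(\bL, \hat{t})$ in $H$, taken modulo $L$, embeds in the component group of $C_{\bH^*}(t)$. That group has exponent dividing the order of $t$. So $B_0/\bar{L}Z$ has a normal $\Pi$-subgroup with quotient $O$. By the Schur--Zassenhaus Theorem, there is a subgroup $\bar{L}Z \leq B \leq B_0$ with $X = DB$ and $B/\bar{L}Z \cong O$.

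Let $e$ be the order of $t$, and let $\bS = \bL/[\bL,\bL]$. We compose $\hat{t}$ with the norm map from the cocharacter lattice of $\bS$ to $\bS^F$. The result is a $B$-invariant homomorphism from that lattice to $\ZZ/e$. It vanishes on the image of a coroot of $\bH$ precisely when the coroot belongs to $\bL$. Lift it to an algebraic character $\xi$ of $\bS$, and put $\xi' = \sum_{b \in O} b \xi$. Then $\xi'$ is $B$-invariant, and $\xi' \equiv |O| \xi$ modulo $e$. Since $|O|$ is prime to $e$, the character $\xi'$ is non-zero on every coroot outside $\bL$. The coroots on which it is non-negative define a $B$-stable parabolic subgroup $\bP$ with Levi complement $\bL$.

\smallskip
Let $i$ be the degree in (D3), and let $M$ be the $\psi$-isotypic part of $\Hom_H(\cH^i, V)$. It is a $B$-module whose character $\mu$ extends $\psi$. Evaluation gives a surjection of $X$-modules $\cH^i \otimes_L M \rightarrow V$. By the claim above, $(-1)^i R(\mu) - \alpha$ is as in (P1).

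The restriction of $\hat{t}$ to $Z(H)$ is the $\Pi$-part of the central character of $\theta$, and it is trivial by hypothesis. So $\hat{t}$ is a $B$-invariant linear character of $\bar{L}Z/Z$, with order prime to $|O|$. For $r \in \Pi$, we can therefore extend the $r$-part of $\hat{t}^{-1}$ to a linear character $\omega_r$ of $B/Z$ having $r$-power order. Define
$$\alpha^\sharp = (-1)^i R \Big( \mu \prod_{r \in \Pi} (1 - \omega_r) \Big) \, .$$
Condition (P2) follows from Lemma \ref{fixed}(1). For (P1), expand the product. Every term other than $\mu$ restricts, up to sign, to an irrep of $L$ whose parameter is obtained from $s$ by deleting some non-trivial primary parts. By (D2), the image of such a term lies above irreps of $H$ whose parameters have smaller order than $s$. None of them is a Galois conjugate of $\theta$.
\end{proof}

We now show that the primes not dividing the order of $s$ cause no difficulty. For $r \neq p$, the argument is related to the theory of basic sets in Geck--Hiss \cite{GH91}. For $r = p$, it is related to the rationality results of Tiep--Zalesski\u{\i} \cite{TZ04}.

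\begin{pro} \label{liemild}
Let $r \geq 7$ be a prime not dividing the order of $s$. Then the layer is mild at $r$, and $m_r(\theta)$ is a power of $2$.
\end{pro}

\begin{proof}
First suppose that $r \neq p$. Let $x \in X$ be $r$-regular. Any element of $D\la x \ra$ has the form $\bar{z} b$, where $z \in H$ is an $r$-element and $b$ is $r$-regular and commutes with $\bar{z}$. Since $\bH$ is simply connected, $\bL = C_\bH(z)$ is connected. So it is a Levi subgroup, and it is stable under $b$.

The image of $\bL$ in the adjoint group has connected centre. So $\ad(z) = \eta(\zeta)$ for some scalar $\zeta$ and some cocharacter $\eta$ of that centre. Let $e$ be the order of $b$, and put $\eta' = \eta + b\eta + ... + b^{e-1}\eta$. Then $\eta'(\zeta) = \ad(z)^e$, so the centralizer of $\eta'$ is $\bL$. Hence $\eta'$ defines a $b$-stable parabolic subgroup with Levi complement $\bL$. Take $B = \bar{L} \la b \ra$.

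By (D2), the irreps of $L$ occurring in the modules $\Hom_H(\cH^i, V)$ have parameters conjugate to $s$. So the central $r$-element $z$ acts trivially on those modules. For $k$ prime to $r$, Lemma \ref{fixed}(2) gives
$$\alpha(\bar{z}^k b) = {}^*\!R(\alpha)(\bar{z}^k b) = {}^*\!R(\alpha)(b) \, .$$
Thus $\alpha$ is $r$-rational on $D \la x \ra$. By Lemma \ref{test}, the layer is mild.

In particular, $\KK = \hQ_r[\theta]$ is unramified. Let $z$ run over representatives of the classes of $r$-elements of $H$. Let $L_z = C_H(z)$, and let $R_z$ and ${}^*\!R_z$ be the usual Lusztig induction and restriction for $L_z$. Let $1_z$ be the characteristic function of the $r$-regular elements of $L_z$. Then $|H|_r 1_z$ is a virtual character, so
$$\Phi = |H|_r \sum_z R_z(1_z \, {}^*\!R_z(\theta))$$
is a $\KK$-valued virtual character of $H$. We have just seen that $\theta(zg) = {}^*\!R_z(\theta)(g)$ for $r$-regular $g \in L_z$. Therefore
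$$\la \Phi, \theta \ra = |H|_r \sum_z \frac{1}{|L_z|} \sum_{g} |\theta(zg)|^2 = |H|_r \la \theta, \theta \ra = |H|_r \, .$$
By (D1), the Lefschetz number of $y \mapsto h y l^{-1}$ vanishes unless $h$ and $l$ have $r$-parts conjugate in $\bH$. So $\Phi$ vanishes on the $r$-singular elements. It is therefore an integer combination of the characters of the projective indecomposable modules in characteristic $r$, and the coefficients are constant on the Galois orbits over $\KK$. Schur indices over finite fields are trivial, so each orbit sum is afforded by a projective lattice over the valuation ring of $\KK$. Thus $m_r(\theta)$ divides both $|H|_r$ and $r-1$, and it is $1$.

\smallskip
Now suppose that $r = p$. Let $u \in H$ be a non-trivial unipotent element. We use the following facts about good characteristic; see Liebeck--Seitz \cite[Theorem 1]{LS12} and Jantzen \cite[Section 5]{Jan04}. There is a cocharacter $\eta$ associated with $u$. Let $\bU_i$ be generated by the root subgroups of $\eta$-weight at least $i$. Then $u \in \bU_2$, and the $\bU_1$-conjugacy class of $u$ is $u \bU_3$. The group $C_{\bU_1}(u)$ is connected, and it permutes the cocharacters associated with $u$ transitively.

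Regard $\Sigma = \la \sigma_p \ra$ both as a subgroup of $\FF_p^\times$ and as a subgroup of $\Aut \la u \ra$. Let $\bN$ consist of those elements of $\eta(\Sigma) \bU_1$ that normalize $\la u \ra$ and act on it through $\Sigma$. For $k \in \Sigma$, the element $\eta(k)$ acts on $\bU_2/\bU_3$ as multiplication by $k^2$. So some element of $\eta(k) \bU_1$ conjugates $u$ to $u^{k^2}$. Since $\Sigma$ has odd order, $\bN/C_{\bU_1}(u) \cong \Sigma$. The group $\bN$ does not depend on $\eta$, nor on the choice of $u$ within its $\Sigma$-orbit. So it is $F$-stable. By Lang's Theorem, $\bN^F$ maps onto $\Sigma$, and the kernel is a $p$-group.

Let $A$ be a $p'$-group acting on $\bH$ by algebraic automorphisms that commute with $F$, stabilize $\la u \ra$, and act on it through $\Sigma$. Then $A$ stabilizes $\bN^F$ and acts trivially on $\Sigma$. By coprime action, there is an $A$-fixed element $w \in H$ of order $|\Sigma|$ that acts on $\la u \ra$ as $\sigma_p$.

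Take $A = \la b \ra$, with $\bar{u} b$ an element of $D \la x \ra$ written as before. Here $b$ fixes $u$ because $Z(H)$ is a $p'$-group. We find that $\bar{u} b$ is conjugate to $\bar{u}^{\sigma_p} b$. By Lemma \ref{test}, the layer is mild. Finally, let $\ell$ be an odd prime dividing $p-1$. An $\ell$-hyperelementary subgroup of $H$ is either a $p'$-group or has the form $\la u \ra \rtimes A$ with $A$ as above. In the second case it lies in
$$(\la u \ra \rtimes \la w \ra) \times C_{A \la w \ra}(u) \, .$$
By the Local Lemma \ref{local}, $m_p(\theta)$ is prime to $\ell$.
\end{proof}

\section{The remaining perfect layers}

Let $(X, D)$ be a perfect layer that is not of Lie type, and let $N$ be a component. By the classification of the finite simple groups and their Schur multipliers \cite[Chapter 6]{GLS}, one of the following holds.

\itm{a} $N$ is an alternating group or its double cover.

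\itm{b} $N/Z(N)$ is sporadic.

\itm{c} $N$ is the Tits group, or $N$ is a cover, involving the exceptional part of the multiplier, of one of
$$A_6, \; A_7, \; L_3(4), \; U_4(3), \; U_6(2), \; S_6(2), \; O_7(3), \; O_8^+(2), \; G_2(3), \; G_2(4), \; F_4(2), \; {}^2E_6(2), \; Sz(8) \, .$$

We take two facts from the Atlas \cite{Atl}. The first is that, in cases (b) and (c), there is no element of order $rr'$ with $r$ and $r'$ distinct odd primes, neither of them a Fermat prime. Indeed, such a product is at least $77$, and $Z(N)$ is a $\{2,3\}$-group. Among the simple groups concerned, only the Monster has elements of order greater than $70$. There, the only element order that is a product of two primes greater than $5$ is $7 \cdot 17$.

The second fact is that the outer automorphisms of $N$ centralizing $Z(N)$ form a $2$-group. The outer automorphism group of $N/Z(N)$ is itself a $2$-group, except for $L_3(4)$, $U_6(2)$, $O_8^+(2)$, ${}^2E_6(2)$ and $Sz(8)$. In those five cases, its odd part has order $3$ and acts without non-trivial fixed points on the $2$-part of the multiplier, while $|Z(N)|$ is even.

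\begin{pro} \label{rest}
For a perfect layer not of Lie type:

\itm{1} There is at most one odd prime $r$ such that $\sigma_r$ moves $\theta$.

\itm{2} If $\sigma_r$ fixes $\theta$, then the layer is mild at $r$.

\itm{3} For every odd prime $r$, the index $m_r(\theta)$ is a power of $2$.
\end{pro}

\begin{proof}
The irrep $\theta$ is a tensor product of $X$-conjugates of a faithful irrep $\theta_0$ of $N$. For (1) and (3), it suffices to consider $\theta_0$.

In case (a), let $k$ be prime to $|N|$. The $k^2$-th power map fixes every class of the alternating group, so the $k^4$-th power map fixes every class of $N$. Each $\sigma_r$ is a fourth power, so it fixes $\theta_0$. In cases (b) and (c), we use the argument of Blichfeldt and Burnside. Given $r \neq r'$, the first fact shows that each value of $\theta_0$ is fixed by $\sigma_r$ or by $\sigma_{r'}$. So
$$\theta_0 + \theta_0^{\sigma_r \sigma_{r'}} = \theta_0^{\sigma_r} + \theta_0^{\sigma_{r'}} \, .$$
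Hence one of the two automorphisms fixes $\theta_0$. This proves (1).

For (2), let $c$ be the twist. Its $r'$-part is fixed by $\sigma_r$, so it has order dividing the order of $\sigma_r$, which is odd. It therefore suffices to show that $c(x)$ has $r$-power order when $x \in X$ has odd order. Suppose that $x$ has an orbit of length $e$ on the components. By the second fact, $x^e$ induces an inner automorphism on each component in that orbit. After multiplying $x$ by an element of $D$, we may assume, for every orbit, that this automorphism is trivial. Then $x$ is a root of unity $\zeta$ times a permutation of the tensor factors of $V$. So $\alpha(x)/\zeta$ is a positive integer, and $c(x) = \zeta^{\sigma_r}/\zeta$ has $r$-power order.

For (3), the Schur indices over $\QQ$ are at most $2$ in case (a) by Turull \cite{Tur92}, and in case (b) by Feit \cite{Fei83}, \cite{Fei96}. In case (c), we apply the Local Lemma \ref{local} to an odd prime $\ell$ dividing $r-1$. An $\ell$-hyperelementary subgroup of $N$ has the form $(\la u \ra \times \la y \ra) \rtimes Q$, where $u$ is an $r$-element, $Q$ is an $\ell$-group, and $y$ has order prime to $r \ell$. We may assume that $u$ and $Q$ are non-trivial. By the first fact, every odd prime dividing the order of $y$ is a Fermat prime, so $Q$ centralizes $y$. It remains to check that the exponent of $Q$ divides $r-1$.

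From the Atlas, $u$ has order $r$, and $(r, \ell)$ is one of $(7,3)$, $(11,5)$, $(13,3)$, $(19,3)$. Put $S = N/Z(N)$. If $r = 19$, then $S = {}^2E_6(2)$, and $N$ has no element of order $27$. If $r = 7$ and $S$ is $G_2(4)$, $F_4(2)$ or ${}^2E_6(2)$, then $Q$ is a subquotient of $\SL_3(4)$, $L_3(2) \times L_3(2)$ or $L_3(2) \times \SL_3(4)$, respectively. So $Q$ has exponent $3$.

In all the other cases, the centralizer of $u$ in $S$ is an $\ell'$-group. So $Q$ acts faithfully on $\la u \ra$ unless $\ell = 3$ and $3$ divides $|Z(N)|$. In that event, $\la u \ra$ is a Sylow subgroup, and $S$ contains $L_2(7)$ or $L_3(3)$ according as $r = 7$ or $r = 13$. These two groups contain $C_r \rtimes C_3$ and have multipliers of order prime to $3$. Hence $Q$ embeds in $C_3 \times C_3$.
\end{proof}

\section{Splitting fields and element orders}

We can now prove a more detailed form of the main theorem for primitive irreps.

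\begin{thm} \label{prim}
Let $\chi$ be a primitive irrep of $G$. Then $G$ has a nilpotent subgroup $E$, with exponent $m$, such that:

\itm{1} The conductor $c(\chi)$ divides $m$.

\itm{2} Some linear character of a subgroup of $E$ occurs in $\chi$ with odd multiplicity.

\itm{3} For every odd prime $r$ not dividing $m$, the index $m_r(\chi)$ is a power of $2$.
\end{thm}

\begin{proof}
We may assume that $G \neq 1$. For each layer of Lie type, let $\Pi_j$ be the set of all primes $r \geq 7$ that divide the order of its parameter and do not divide $|Z(D_j)|$. Let $\Pi$ be the union of the $\Pi_j$. Using the Probe Theorem \ref{probe}, form the function $f$ of Lemma \ref{galois}(2).

Suppose that $r \geq 7$ and $r \notin \Pi$, and that $\tau_r$ fixes $\chi$. By Lemma \ref{galois}(1), $\tau_r$ fixes the character $\theta_j$ of each perfect layer, so $r$ does not divide $|Z(D_j)|$. Hence $r$ divides the order of no parameter. Thus Proposition \ref{liemild} applies, at $r$, to every layer of Lie type.

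Let $n$, $\Gamma$ and $\Gamma_r$ be as in Section 2. Consider the primes $r$ dividing $n$ for which $|\Gamma_r|$ is odd. We call such an $r$ {\bf wild} if $r^2$ divides $n$, and {\bf stray} if $n_r = r \notin \Pi$. We shall find a linear character $\lambda$ of $\Gamma$ that is non-trivial on $\Gamma_r$ for all wild and stray $r$.

Let $r$ be stray. Then $\Gamma_r$ is the image of the whole of $\hZ_r^\times$, and it has odd order dividing $r-1$. So $\tau_r$ fixes $\chi$, while $\sigma_r$ generates $\Gamma_r$ and moves $\chi$. In particular, $r \geq 7$. By Proposition \ref{assemble}(1), some perfect layer is not mild at $r$. We have just seen that it cannot be of Lie type. By Proposition \ref{rest}, its character $\theta_j$ is moved by $\sigma_r$ and fixed by $\sigma_{r'}$ for all $r' \neq r$. Since $\QQ[\theta_j] \leq \QQ[\chi]$, there is a linear character $\lambda_r$ of $\Gamma$, of odd prime power order, that is non-trivial on $\Gamma_r$ and trivial on $\Gamma_{r'}$ for all the other stray primes $r'$.

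The groups $\Gamma_r$ with $r$ wild have distinct prime orders. So some $\lambda$ is non-trivial on all of them. For each stray $r$ in turn, replace $\lambda$ with one of $\lambda$, $\lambda \lambda_r$, $\lambda \lambda_r^2$. At most one of the three is trivial on $\Gamma_r$. The character $\lambda_r$ is non-trivial on at most one wild subgroup, and at most one of the three is trivial on that subgroup. So one choice deals with $r$ and spoils nothing. This yields the required $\lambda$.

Apply the Detection Lemma \ref{detect} to $f$ and $(2, \lambda)$. We obtain $E$ and $\phi$ satisfying (2). The order of $\phi$ divides $m$, so $n_r$ divides $m$ for every detected $r$. Since $f$ does not vanish on $E$, every prime in $\Pi$ divides $m$. An undetected prime $r$ satisfies $n_r = r \in \Pi$. This proves (1).

Finally, let $r$ be an odd prime not dividing $m$. If $r < 7$, then (3) follows from Theorem \ref{schur}(3). Otherwise, $r \notin \Pi$, and $\chi$ is $r$-rational by (1). So the characters $\theta_j$ of the perfect layers are $r$-rational. By Propositions \ref{liemild} and \ref{rest}, every perfect layer is mild at $r$, and every $m_r(\theta_j)$ is a power of $2$. Now (3) follows from Proposition \ref{assemble}(2).
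\end{proof}

\begin{proof}[Proof of the Element Splitting Theorem \ref{main}]
Every irrep is induced from a primitive irrep of a subgroup, and induction preserves affordability over a field. So we may assume that $\chi$ is primitive. Take $E$ and $m$ as in Theorem \ref{prim}. Being nilpotent, $E$ has an element of order $m$.

By part (1) of that theorem, $\QQ_m$ contains $\QQ[\chi]$. By part (2) and Theorem \ref{schur}(1), the Schur index of $\chi$ over $\QQ_m$ is odd. Now consider the local indices over $\QQ_m$. At the infinite places and the places above $2$, they are at most $2$. Above an odd prime dividing $m$, they are $1$, by Theorem \ref{schur}(3). Above any other odd prime, they are powers of $2$, by part (3). So the Schur index is also a power of $2$. Therefore it is $1$, and $\chi$ is affordable over $\QQ_m$.
\end{proof}

When there is no layer of Lie type, the set $\Pi$ is empty and every prime divisor of $c(\chi)$ is detected. The order of $\phi$ is then divisible by $c(\chi)$, and we obtain another case of the eigenvalue conjecture.

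\begin{cor} \label{noLie}
Let $\chi$ be a primitive irrep of a finite group with no composition factor of Lie type. Then some element has an eigenvalue of order $c(\chi)$ in the irrep $\chi$.
\end{cor}

In general, a probe forces the primes in $\Pi$ to divide the order of $E$, but it does not force them to divide the order of $\phi$. The former is all that a splitting field requires. The latter is what our argument lacks for a proof of the eigenvalue conjecture.

\end{document}
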